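\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}[block]{\large\scshape\filcenter}{\thesection.}{0.5ex}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5ex}{}[.]
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\NN}{\mathcal{N}}

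\title{On the optimal gradient complexity of nonconvex minimization\\ with Hessians of low effective rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to one logarithmic factor, how many gradient evaluations a deterministic method needs to find an $\eps$-stationary point of a nonconvex function whose Hessian is Lipschitz continuous and has singular values bounded by a given sequence. The upper bound comes from a Tikhonov-regularized Newton iteration, preconditioned by a Nystr\"om approximation whose rank is tied to the regularization parameter. The lower bound comes from a new family of hard functions in few variables. In dimension $d\gtrsim\log^2(1/\eps)$ the complexity is $\min\{d^{1/3}\eps^{-3/2},\eps^{-7/4}\}$, so the best known dependence on the dimension is optimal. For Hessians of bounded nuclear norm it is $\eps^{-8/5}$ in infinite dimension, which improves the known bound $\eps^{-5/3}$ and cannot be improved further.
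\end{abstract}

\section{Introduction}

A basic task of nonconvex optimization is to find, for a smooth function $f$ on a Hilbert space $\XX$, a point $x$ with
\begin{equation}\label{eq:goal}
\norm{\nabla f(x)}\le\eps .
\end{equation}
Suppose that the Hessian of $f$ is $L$-Lipschitz and that $f(0)-\inf f\le\Delta$. If Hessians are available, cubic regularization solves \eqref{eq:goal} in $O(T)$ steps \cite{NP06}, where
\[
T:=L^{1/2}\Delta\,\eps^{-3/2},
\]
and this is optimal in high dimension \cite{CDHS1}. In large problems one usually has only gradients. If these are Lipschitz too, then $O(\eps^{-7/4})$ evaluations suffice \cite{CDHS17,LiLin}. The deterministic lower bound $\eps^{-12/7}$ of \cite{CDHS2} was recently raised to $\eps^{-7/4}$ \cite{Zhou}.

These lower bounds use at least as many variables as there are evaluations. Two lines of work show that one can do better on other functions. In dimension $d$, reusing Hessian information led to the bounds $d^{1/2}\eps^{-3/2}$ \cite{DCJ,DG} and $d^{1/4}\eps^{-13/8}$ \cite{JMP}, and then to $\tilde O(d^{1/3}\eps^{-3/2})$ \cite{ABSZ}. In arbitrary dimension, decay of the Hessian spectrum can be exploited \cite{LZXYF,DSJ}. For Hessians of bounded nuclear norm, \cite{LZXYF} obtains $\tilde O(\eps^{-5/3})$ with a randomized method. To the best of our knowledge, the optimal complexity has remained open in both settings.

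We settle both questions for deterministic methods. Our starting point is an idea of Parzer and Scherzer \cite{PS22} from the theory of ill-posed problems. They read ensemble Kalman inversion as Tikhonov regularization with a low-rank operator, build that operator by the Nystr\"om method, and raise its rank in step with the regularization parameter until a discrepancy principle is met. We carry this scheme over to the regularized Newton equation, where the parameter is $\alpha=\sqrt{L\eps}$. If the $j$-th singular value of the Hessian is at most $\lambda_j$, the right coupling turns out to be $\lambda_J\approx\alpha J^{2/3}$. We prove that the optimal number $\NN(\eps)$ of evaluations satisfies
\begin{equation}\label{eq:main}
c\,TJ^{1/3}\ \le\ \NN(\eps)\ \le\ C\,TJ^{1/3}\log(24\,T\lambda_1/\alpha)
\end{equation}
whenever $C\log^2T\le J\le cT^{3/2}$. This holds for every sequence $(\lambda_j)$, with absolute constants $c$ and $C$.

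The material is arranged in four parts.
\begin{itemize}
\item The rest of this section fixes the notation and the function class.
\item Section~\ref{sec:tikhonov} analyzes one regularized Newton step with a Nystr\"om preconditioner.
\item Section~\ref{sec:adaptive} defines the adaptive method and proves the upper bound (Theorem~\ref{thm:upper}).
\item Section~\ref{sec:lower} proves the lower bound (Theorem~\ref{thm:lower}), derives the special cases above (Corollary~\ref{cor:cases}), and credits the earlier techniques that we use.
\end{itemize}
An appendix shows how products with the Hessian are obtained from gradients.

\subsection{Notation and terminology}
\begin{enumerate}
\item $\XX$ is a real separable Hilbert space, of finite or infinite dimension.
\item For a bounded operator $H$, we put $s_j(H):=\inf\{\norm{H-R}:\operatorname{rank}R<j\}$. For compact $H$ these are the singular values.
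\item For self-adjoint $A,B$, we write ``$A\preceq B$ on $K$'' if $\inner{z}{Az}\le\inner{z}{Bz}$ for all $z$ in the subspace $K$. Scalars stand for multiples of the identity.
\item For a finite-dimensional subspace $V$, $\det_VM$ is the determinant of the compression of $M$ to $V$.
\item $c$ and $C$ are positive absolute constants that may change from line to line. The symbols $\tilde O$ and $\tilde\Theta$ hide logarithmic factors.
\end{enumerate}

\subsection{Stationary points under spectral decay}
Fix $L,\Delta>0$ and a sequence $\lambda_1\ge\lambda_2\ge\dots\ge0$ with $\lambda_j=0$ for $j>\dim\XX$.

\begin{assumption}\label{ass}
The function $f:\XX\to\R$ is twice continuously differentiable, and
\begin{enumerate}
\item $\norm{\nabla^2f(x)-\nabla^2f(x')}\le L\norm{x-x'}$ for all $x,x'\in\XX$,
\item $f(0)-\inf f\le\Delta$,
\item $s_j(\nabla^2f(x))\le\lambda_j$ for all $x\in\XX$ and all $j$.
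\end{enumerate}
\end{assumption}

\begin{definition}[Gradient complexity]
A \emph{deterministic method} produces queries $x_1,x_2,\ldots\in\XX$, each a function of the values and gradients of $f$ at the earlier queries. The \emph{complexity} $\NN(\eps)$ is the least $N$ such that some method has a point with \eqref{eq:goal} among its first $N$ queries, for every $f$ satisfying Assumption~\ref{ass}.
\end{definition}

As usual in this model, arithmetic is exact and is not counted.

\begin{definition}[Critical rank]
Put $\alpha:=\sqrt{L\eps}$ and $\kappa:=\lambda_1/\alpha$. We assume throughout that $\kappa\ge1$ and $T\ge1$. The \emph{critical rank} is
\begin{equation}\label{eq:J}
J:=\max\{j\ge1:\ \lambda_j\ge\alpha j^{2/3}\}.
\end{equation}
\end{definition}

\begin{example}\label{ex}
If $\XX=\R^d$ and $\lambda_1=\dots=\lambda_d$, then (3) only says that the gradient is $\lambda_1$-Lipschitz, and $J=\min\{d,\lfloor\kappa^{3/2}\rfloor\}$. If $\lambda_j=\lambda_1j^{-\eta}$, then $J=\lfloor\kappa^{3/(3\eta+2)}\rfloor$.
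\end{example}

Replacing $f$ by $x\mapsto L^{1/2}\eps^{-3/2}f(\sqrt{\eps/L}\,x)$ leaves $T$, $\kappa$, $J$ and $\NN$ unchanged. In all proofs we may therefore assume
\begin{equation}\label{eq:normal}
L=\eps=\alpha=1,\qquad\Delta=T,\qquad\lambda_1=\kappa .
\end{equation}

\section{Newton steps as approximate Tikhonov regularization}\label{sec:tikhonov}

Throughout this section, Assumption~\ref{ass} and \eqref{eq:normal} are in force.

\subsection{Regularized Newton steps}
We call a self-adjoint operator $H$ a \emph{surrogate at $x$} if $\norm{H-\nabla^2f(x)}\le1/10$. Gradients give exact access to a surrogate, in the following sense. The proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:surrogate}
Given $\nabla f(x)$, one can answer any adaptive sequence of requests $v_1,v_2,\ldots\in\XX$, using at most one gradient evaluation per request, so that the following holds. For each $N$ there is a surrogate $H$ at $x$ for which the first $N$ answers are exactly $Hv_1,\ldots,Hv_N$.
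\end{lemma}

Let $g=\nabla f(x)$. The Tikhonov-regularized Newton equation is $(H+\alpha)s=-g$. Both an approximate solution and a direction of negative curvature give progress.

\begin{lemma}\label{lem:progress}
Let $H$ be a surrogate at $x$ and $A:=H+1$.
\begin{enumerate}
\item If $\norm v=1$, $\inner{v}{Hv}\le-1/2$ and $\inner gv\le0$, then $f(x+v/2)\le f(x)-1/40$.
\item Let $\inner{s}{As}\ge0$, and suppose that $s$ passes the discrepancy test
\begin{equation}\label{eq:discrepancy}
\norm{g+As}\le1/10 .
\end{equation}
If $\norm s\le1/2$, then $\norm{\nabla f(x+s)}\le1$. Otherwise $f(x+s/(2\norm s))\le f(x)-1/40$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\norm u=1/2$, Taylor's formula gives
\[
f(x+u)-f(x)\le\inner gu+\tfrac12\inner u{Hu}+\tfrac1{80}+\tfrac1{48}=\inner gu+\tfrac12\inner u{Hu}+\tfrac1{30}.
\]
In case (1), the choice $u=v/2$ makes the right-hand side at most $-\frac1{16}+\frac1{30}<-\frac1{40}$.

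In case (2), put $e=g+As$. If $\norm s\le1/2$, then $\norm{\nabla f(x+s)}\le\norm{e-s}+\frac1{20}+\frac18<1$. Otherwise let $u=\theta s$ with $\theta=1/(2\norm s)<1$. Then
\[
\inner gu+\tfrac12\inner u{Hu}=\inner eu-\left(\theta-\tfrac12\theta^2\right)\inner s{As}-\tfrac12\norm u^2\le\tfrac1{20}-\tfrac18 ,
\]
so $f$ decreases by at least $1/24$.
\end{proof}

\subsection{Nystr\"om approximation of an earlier Hessian}\label{sec:nystrom}
We fix the parameters
\begin{equation}\label{eq:mr}
m:=\lceil(J+1)^{2/3}\rceil\ge2,\qquad r:=\lceil7\sqrt m\,\log(24\kappa T)\rceil .
\end{equation}
By \eqref{eq:J}, $\lambda_j\le m$ for all $j>J$. Let $\bar H$ be a surrogate at a reference point $\bar x$, and put $M:=\bar H+2m$. This operator need not be positive on all of $\XX$.

\begin{definition}[Nystr\"om approximation]
Let $V\subset\XX$ be a finite-dimensional subspace with $M\succeq m$ on $V$, and let $\iota:V\to\XX$ be the inclusion. We set
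\[
N_V:=M\iota\,(\iota^*M\iota)^{-1}\iota^*M,\qquad P_V:=N_V+m ,
\]
with $N_{\{0\}}=0$.
\end{definition}

The operator $N_V$ is positive semidefinite and is computable from the action of $M$ on $V$. Completing the square gives
\begin{equation}\label{eq:schur}
\inner z{(M-N_V)z}=\min_{v\in V}\inner{z-v}{M(z-v)}\qquad\text{for all }z\in\XX .
\end{equation}
Since $\norm M\le\kappa+\frac1{10}+2m\le3\kappa m$ and $\norm{N_V}\le\norm M^2/m$, we also have
\begin{equation}\label{eq:cond}
\norm{P_V}\norm{P_V^{-1}}\le1+9\kappa^2\le16\kappa^2 .
\end{equation}

We shall enlarge $V$ only by directions in which the approximation is poor. The next lemma shows that the rank then stays close to $J$.

\begin{lemma}[Bound on the rank]\label{lem:rank}
Let $V_0=\{0\}$ and $V_i=V_{i-1}+Z_i$ for $i=1,\ldots,N$, with finite-dimensional $Z_i$. Suppose that $M\succeq m$ on $V_N$ and that $M-N_{V_{i-1}}\succeq8m$ on $Z_i$ for each $i$. Then
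\[
\sum_{i=1}^N\dim Z_i=\dim V_N\le J\log_2(1+\kappa).
\]
\end{lemma}

\begin{proof}
The operator $M-N_{V_{i-1}}$ vanishes on $V_{i-1}$, so $Z_i\cap V_{i-1}=\{0\}$. Join orthonormal bases of $V_{i-1}$ and $Z_i$ to a basis of $V_i$. Its Gram determinant is at most one. By the Schur complement formula,
\[
\det\nolimits_{V_i}M\ \ge\ \det\nolimits_{V_{i-1}}M\cdot\det\nolimits_{Z_i}(M-N_{V_{i-1}})\ \ge\ (8m)^{\dim Z_i}\det\nolimits_{V_{i-1}}M .
\]
Hence $\det_{V_N}M\ge(8m)^{\dim V_N}$.

On the other hand, the $j$-th largest eigenvalue of the compression of $M$ to $V_N$ is at most $\lambda_j+\frac1{10}+2m$. This is at most $4m(1+\kappa)$ for $j\le J$, and at most $4m$ for $j>J$. Thus $\det_{V_N}M\le(4m)^{\dim V_N}(1+\kappa)^J$. Comparing the two bounds proves the claim.
\end{proof}

\subsection{The discrepancy test}
A deterministic method cannot certify that $N_V$ is close to $M$. It does not need to: whenever the discrepancy test fails, the work just spent exposes many directions in which the approximation is poor.

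\begin{proposition}\label{prop:dichotomy}
Let $H$ be self-adjoint with $\norm{H-\bar H}\le m/2$, and let $\norm g\le\sqrt{2\kappa T}$. Put $A=H+1$, $P=P_V$ and
\begin{equation}\label{eq:krylov}
K:=\operatorname{span}\{(P^{-1}A)^iP^{-1}g:\ 0\le i<2r\}.
\end{equation}
Suppose that $A\succeq1/2$ on $K$ and $M\succeq m$ on $V+K$. Then at least one of the following holds.
\begin{enumerate}
\item Some $s\in K$ satisfies \eqref{eq:discrepancy}.
\item There is a subspace $Z\subset K$ of dimension $r$ with $M-N_V\succeq8m$ on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (2) fails. Then $M-N_V\preceq8m$ on a subspace $K'\subset K$ of codimension less than $r$ in $K$.

The bound on $H-\bar H$ gives $M-3m\preceq A\preceq M$. By \eqref{eq:schur}, $N_V\preceq M$ on $K$. Consequently,
\[
P\preceq A+4m\preceq9mA\quad\text{on }K,\qquad A\preceq N_V+8m\preceq8P\quad\text{on }K' .
\]
Let $\hat A=P^{-1/2}AP^{-1/2}$ and $\hat g=P^{-1/2}g$, and let $\hat A_K$ be the compression of $\hat A$ to $P^{1/2}K$. By the min-max principle, all eigenvalues $\theta_i$ of $\hat A_K$ are at least $1/(9m)$, and fewer than $r$ of them exceed $8$.

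Let $\pi_0$ be the Chebyshev polynomial of degree $r$ for the interval $[1/(9m),8]$, scaled so that $\pi_0(0)=1$. On this interval, $|\pi_0|\le2\exp(-2r/\sqrt{72m})$. Define
\[
\pi(\theta):=\pi_0(\theta)\prod_{\theta_i>8}(1-\theta/\theta_i).
\]
Then $\pi(0)=1$, $\deg\pi<2r$, and $|\pi(\theta_i)|\le2\exp(-2r/(9\sqrt m))$ for all $i$.

We have $\hat A^i\hat g\in P^{1/2}K$ for $i<2r$, and hence $\pi(\hat A)\hat g=\pi(\hat A_K)\hat g$. Since $\pi(0)=1$, there is $s\in K$ with $g+As=P^{1/2}\pi(\hat A)\hat g$. By \eqref{eq:cond} and \eqref{eq:mr},
\[
\norm{g+As}\le4\kappa\cdot2\,(24\kappa T)^{-14/9}\sqrt{2\kappa T}\le1/10 .\qedhere
\]
\end{proof}

\section{The adaptive Nystr\"om--Newton method}\label{sec:adaptive}

\subsection{Description of the method}
The iteration runs in \emph{epochs}. Each epoch keeps one reference point and consists of $m$ moves of length $1/2$, in the units \eqref{eq:normal}. All products with $H$ and $\bar H$ are supplied by Lemma~\ref{lem:surrogate}.

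\begin{definition}[Adaptive Nystr\"om--Newton method]\label{def:method}
Start at $x=0$. At the beginning of an epoch, set $\bar x=x$ and $V=\{0\}$, and start a surrogate $\bar H$ at $\bar x$. Then repeat the following \emph{pass} until $m$ moves have been made.
\begin{enumerate}
\item Evaluate $g=\nabla f(x)$ and start a surrogate $H$ at $x$. Build the space $K$ from \eqref{eq:krylov}, and compute the action of $H$ and $\bar H$ on $K$.
\item \emph{Negative curvature.} Look for a unit vector $v\in K$ with $\inner v{Av}<1/2$, or a unit vector $v\in V+K$ with $\inner v{Mv}<m$. If there is one, choose its sign so that $\inner gv\le0$, move to $x+v/2$, and end the pass.
\item \emph{Discrepancy test.} Let $s$ minimize $\norm{g+As}$ over $K$. If \eqref{eq:discrepancy} holds and $\norm s\le1/2$, query $x+s$ and stop. If \eqref{eq:discrepancy} holds and $\norm s>1/2$, move to $x+s/(2\norm s)$ and end the pass.
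\item \emph{Increase of the rank.} Otherwise, replace $V$ by $V+Z$, where $Z$ is as in Proposition~\ref{prop:dichotomy}(2).
\end{enumerate}
\end{definition}

Steps 2--4 need no further evaluations, because the action of $M$ on $V+K$ and of $A$ on $K$ is known. The method never uses function values.

\subsection{Convergence analysis}

\begin{theorem}\label{thm:upper}
Under Assumption~\ref{ass}, the method of Definition~\ref{def:method} stops at a point satisfying \eqref{eq:goal} after at most
\[
C\,(TJ^{1/3}+J)\log(24\kappa T)
\]
gradient evaluations.
\end{theorem}

\begin{proof}
Consider any finite initial part of the run. By Lemma~\ref{lem:surrogate}, all products in it are exact products with fixed surrogates: one $\bar H$ for each epoch and one $H$ for each pass. We show by induction over the passes that $f(x)\le f(0)$, that $M\succeq m$ on $V$, and that every step is well defined.

During a pass we have $\norm{x-\bar x}\le(m-1)/2$. Hence
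\[
\norm{H-\bar H}\le\tfrac12(m-1)+\tfrac15\le\tfrac m2 .
\]
Since $\nabla f$ is $\kappa$-Lipschitz, $\inf f\le f(x)-\norm g^2/(2\kappa)$. Together with $f(x)\le f(0)$ this gives $\norm g\le\sqrt{2\kappa T}$.

A vector found in step 2 satisfies $\inner v{Hv}<-1/2$. This is clear for the first kind. For the second kind, $\inner v{\bar Hv}<-m$, so $\inner v{Hv}<-m/2$. If step 2 finds no vector, then the hypotheses of Proposition~\ref{prop:dichotomy} hold. Step 4 is therefore possible whenever it is reached, and it preserves $M\succeq m$ on $V$. By Lemma~\ref{lem:progress}, each move lowers $f$ by at least $1/40$, and the stopping point satisfies \eqref{eq:goal}. This completes the induction.

It follows that there are at most $40T$ moves and at most $40T/m+1$ epochs. By Lemma~\ref{lem:rank}, step 4 occurs at most $J\log_2(1+\kappa)/r$ times per epoch. Every pass moves, stops or executes step 4, and it costs at most $4r+2\le5r$ evaluations. So the method stops, and its total cost is at most
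\[
5r\,(40T+1)+5\,(40T/m+1)\,J\log_2(1+\kappa).
\]
The claim follows from $J/m\le J^{1/3}$ and $r\le CJ^{1/3}\log(24\kappa T)$.
\end{proof}

\begin{remark}
The coupling \eqref{eq:J} balances two costs. An approximation of rank $J$ costs about $J$ evaluations and leaves an error $\lambda_J=m\alpha$. The Hessian drifts by that amount in $m$ moves, and each move costs about $\sqrt m$ evaluations. The two costs agree when $J=m^{3/2}$.
\end{remark}

\section{Optimality of the coupling}\label{sec:lower}

We now build functions on which every method must pay for every epoch. They have two kinds of variables. The first kind carries a \emph{block}, which takes about $m^{3/2}$ queries to solve and lowers $f$ by only $O(m)$. The second kind carries a binary \emph{counter}, which switches one block off and the next one on. All blocks share the same variables, so the dimension stays of order $m^{3/2}$ up to the few variables of the counter.

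In this section $m$ and $r_\ell$ are new parameters, unrelated to \eqref{eq:mr}. We fix a smooth nondecreasing $S:\R\to[0,1]$ with $S=0$ on $(-\infty,0]$ and $S=1$ on $[1,\infty)$. All derivatives of $S$ vanish wherever $S\in\{0,1\}$. We put
\[
\phi(z)=\int_{-\infty}^zS(8y)S(2-y)\,dy,\qquad\nu(z)=\int_{-\infty}^zS(y+2)S(2-y)\,dy,\qquad\chi(z)=\int_0^zS(2-y)\,dy .
\]
These functions are nondecreasing, and we use the following properties.
\begin{itemize}
\item $\phi'$ is supported in $[0,2]$ and equals $1$ on $[1/8,1]$.
\item $\nu'$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Also $0\le\nu\le4$.
\item $\chi(z)=z$ for $z\le1$, and $\chi$ is constant on $[2,\infty)$.
\end{itemize}

\subsection{A single block}
Let $s\ge1$ be an integer, $m=s^2$ and $k=s^3$. For $\zeta=(\zeta_0,\ldots,\zeta_k)\in\R^{k+1}$, we call $z_i:=\zeta_{is}$, $i=0,\ldots,m$, the \emph{links}. Put $\omega_p=1$ if $s$ divides $p$, and $\omega_p=1/s$ otherwise. Define
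\[
y_p:=\zeta_p/\sqrt{\omega_p},\qquad q(\zeta):=\frac s2\sum_{p=1}^k(y_p-y_{p-1})^2=:\tfrac12\inner\zeta{B\zeta}.
\]
Since $y_p^2\le s\zeta_p^2$, we have $0\preceq B\preceq4m$. Let $C_0=40+40\norm{S'}_\infty$ and $\Lambda=4(C_0+1)m^3$. For $0\le\mu\le40$, set
\begin{equation}\label{eq:block}
G_\mu(\zeta):=\Lambda\chi\big(q(\zeta)/\Lambda\big)-10\,\nu(z_0)-10\sum_{i=1}^m\phi(z_i)-\mu S(z_m).
\end{equation}

\begin{lemma}\label{lem:block}
There is an absolute constant $C_1$ such that the following hold for all $0\le\mu\le40$.
\begin{enumerate}
\item If $\zeta_p=\dots=\zeta_k=0$, then $\nabla G_0(\zeta)$ is supported on the coordinates $0,\ldots,p$.
\item $G_\mu(0)\le0$, $G_\mu\ge-C_1m$, and $\norm{D^iG_\mu}\le C_1m^{3-i}$ for $i=0,\ldots,3$.
\item If $0<a\le1$ and $\norm{\zeta+a\nabla G_\mu(\zeta)}\le1/100$, then $|G_\mu(\zeta)|\le C_1m$.
\item If $\norm{\zeta+\nabla G_\mu(\zeta)}\le1/100$, then $\zeta_k>1$.
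\end{enumerate}
\end{lemma}

\begin{proof}
(1) The matrix $B$ is tridiagonal, and $\phi'(0)=0$.

(2) The first term of \eqref{eq:block} lies in $[0,2\Lambda]$. Its derivatives vanish unless $q\le2\Lambda$, and there $\norm{\nabla q}\le\sqrt{8mq}\le Cm^2$. Since $\norm{D^2q}\le4m$ and $D^3q=0$, the chain rule bounds its $i$-th derivative by $Cm^{3-i}$. The other terms are nonpositive and form a sum of $m+1$ bounded functions of distinct coordinates. Their value is $O(m)$, their gradient is $O(\sqrt m)$, and their second and third derivatives are $O(1)$.

(3) Write $\nabla G_\mu=\chi'(q/\Lambda)B\zeta-F$. The vector $F$ is nonnegative and supported on the links. Its entry at link $i$ vanishes unless $|z_i|\le2$, so $\inner F\zeta\le C_0m$. Taking the inner product of $\zeta+a\nabla G_\mu(\zeta)$ with $\zeta$ gives
\[
\tfrac12\norm\zeta^2+2a\chi'(q/\Lambda)\,q\le aC_0m+1 .
\]
Hence $q\le2m\norm\zeta^2\le4m(aC_0m+1)\le\Lambda$, and so $\chi'(q/\Lambda)=1$. The same display then gives $q\le(aC_0m+1)/(2a)$. Using the first bound if $am\le1$ and the second if $am>1$, we get $q\le4(C_0+1)m$. This proves (3).

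(4) By the proof of (3), $\norm{(1+B)\zeta-F}\le1/100$. So $\zeta^*:=(1+B)^{-1}F$ satisfies $\norm{\zeta-\zeta^*}\le1/100$. In the variables $y$, the equation for $\zeta^*$ reads
\begin{equation}\label{eq:string}
\omega_py_p^*+s\sum_{p'\sim p}(y_p^*-y_{p'}^*)=F_p\ge0,\qquad p=0,\ldots,k,
\end{equation}
where $p'\sim p$ runs over the neighbors of $p$. Evaluating \eqref{eq:string} at a minimum of $y^*$ shows $y^*\ge0$. Between consecutive links we have $F_p=0$, so $y^*$ is convex there and lies below its linear interpolant.

Multiply \eqref{eq:string} by the tent function $(1-|p-is|/s)_+$ and sum over $p$. Summation by parts turns the second term into $\sum_{i'\sim i}(z_i^*-z_{i'}^*)$. By convexity, the first term contributes at most $z_i^*+\sum_{i'\sim i}(z_i^*+\frac14z_{i'}^*)$. With $z_{-1}^*:=0$, we obtain
\begin{equation}\label{eq:ignite}
5z_i^*\ge F_{is}+\tfrac34z_{i-1}^*,\qquad i=0,\ldots,m .
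\end{equation}
We now show $z_i>1$ by induction on $i$. We have $z_0\ge-1/100$. If $z_0\le1$, then $F_0\ge10$, and \eqref{eq:ignite} gives $z_0^*\ge2$, a contradiction. Next suppose $z_{i-1}>1$. Then \eqref{eq:ignite} gives $z_i\ge0.15\cdot0.99-0.01>1/8$. If $z_i\le1$, then $F_{is}\ge10$ and $z_i^*\ge2$, again a contradiction. Hence $\zeta_k=z_m>1$.
\end{proof}

\subsection{A hidden counter}
Let $n,D\ge1$ be integers, and let $t=(t_1,\ldots,t_n)$ with $t_\ell\in\R^D$. We index a binary tree by words over $\{0,1\}$. A word of length $n-\ell$ is a \emph{node of level $\ell$} if $1\le\ell\le n$, and a \emph{leaf} if $\ell=0$. The leaves are ordered lexicographically.

Every leaf except the last one has the form $w=v01\cdots1$ for a unique node $v$. We call $v=e(w)$ the \emph{exit} of $w$. Each node is the exit of exactly one leaf.

Let $b(t_\ell)=(1+\norm{t_\ell}^2)^{1/2}$ and $r_\ell=R\,(3/2)^\ell$, where $R\ge1$ is fixed below. To a node $v$ of level $\ell$ we attach a unit vector $u_v\in\R^D$ and the functions
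\[
\sigma_v=\inner{u_v}{t_\ell}-\tfrac12b(t_\ell),\qquad\psi_{v0}=1-S(\sigma_v/r_\ell-1),\qquad\psi_{v1}=S(\sigma_v/r_\ell-2).
\]
The derivative of $\sigma_v$ in the direction $u_v$ is at least $1/2$. We further set
\[
h_\ell(z)=10\int_{-\infty}^zS(y)S(3r_\ell+1-y)\,dy,\qquad W_0=0,\qquad W_\ell=2W_{\ell-1}+40r_\ell .
\]
Then $0\le h_\ell\le40r_\ell$, $h_\ell=0$ on $(-\infty,0]$, $h_\ell'=10$ on $[1,3r_\ell]$, and $W_\ell\le120R\,2^\ell$.

Put $\Phi_w=0$ for leaves. For a node $v$ of level $\ell$, define recursively
\begin{equation}\label{eq:Phi}
\Phi_v:=\psi_{v0}\Phi_{v0}+(1-\psi_{v0})W_{\ell-1}+\psi_{v1}\Phi_{v1}+h_\ell(\sigma_v).
\end{equation}
By induction, $\Phi_v$ depends only on $t_1,\ldots,t_\ell$ and satisfies $0\le\Phi_v\le W_\ell$. We write $\Phi$ for the function at the root.

Finally, for a leaf $w$, let $a_w$ be the product of the $n$ functions $\psi_{w'}$, where $w'$ runs over the nonempty prefixes of $w$. Since $\psi_{v0}\psi_{v1}=0$, at most one $a_w$ is positive at any point. All derivatives of $a_w$ vanish where $a_w=0$.

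\begin{lemma}\label{lem:counter}
We have $\norm{D^ia_w}\le CR^{-i}$ for $i=1,2,3$, and $\norm{D^2\Phi}+\norm{D^3\Phi}\le C$. The constant does not depend on $n$, $D$, $R$ or the vectors $u_v$.
\end{lemma}

\begin{proof}
By polarization it suffices to bound the derivatives $\partial^i$ along one unit vector $\xi=(\xi_1,\ldots,\xi_n)$. Let $1\le i\le3$. We have $\norm{D^ib}\le Cb^{1-i}$, and so $|\partial^ih_\ell(\sigma_v)|\le C\norm{\xi_\ell}^i$.

The derivatives of $\psi_{v0}$ and $\psi_{v1}$ vanish unless $\sigma_v\ge r_\ell$, in which case $b(t_\ell)\ge r_\ell$. Their $i$-th derivatives are therefore at most $(C/r_\ell)^i$. Leibniz' rule gives $|\partial^ia_w|\le(\sum_\ell C/r_\ell)^i\le CR^{-i}$.

Let $\beta_i(\ell)$ be the supremum of $|\partial^i\Phi_v|$ over all points and all nodes of level $\ell$, and put $\beta_0(\ell)=W_\ell$. At any point, one of $\psi_{v0},\psi_{v1}$ vanishes with all its derivatives. So \eqref{eq:Phi} gives
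\[
\beta_i(\ell)\le\beta_i(\ell-1)+C\sum_{j=0}^{i-1}r_\ell^{\,j-i}\beta_j(\ell-1)+C\norm{\xi_\ell}^i .
\]
For $i=1$ this yields $\beta_1(\ell)\le C(4/3)^\ell$. For $i=2$, and then for $i=3$, the increment is at most $C(8/9)^\ell+C\norm{\xi_\ell}^2$. Its sum over $\ell$ is bounded.
\end{proof}

By Lemma~\ref{lem:counter} we can fix $R=C_2m$, with an absolute constant $C_2\ge1$, so that
\begin{equation}\label{eq:slow}
\norm{\nabla a_w}\le1/(C_1m).
\end{equation}
To each leaf $w$ we attach a linear isometry $U_w:\R^{k+1}\to\R^{2k+2}$. Put $\mu_w(t)=10\,\nu(\sigma_{e(w)}(t))$, and $\mu_w=0$ for the last leaf. For $x\in\R^{2k+2}$, the hard function is
\begin{equation}\label{eq:hard}
f(t,x):=\sum_{\ell=1}^nb(t_\ell)-\Phi(t)+\tfrac12\norm x^2+\sum_wa_w(t)\,\Gamma_w(t,x),\qquad\Gamma_w(t,x):=G_{\mu_w(t)}(U_w^*x).
\end{equation}

\begin{proposition}\label{prop:hard}
There is an absolute constant $C_*\ge1$ such that, for every choice of the $u_v$ and $U_w$:
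\begin{enumerate}
\item $\norm{D^2f}\le C_*m$, $\ \norm{D^3f}\le C_*$, and $f(0)-\inf f\le C_*2^nm$.
\item If $\norm{\nabla f(t,x)}\le1/100$, then the last leaf $w$ satisfies $a_w(t)=1$ and $(U_w^*x)_k>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The derivatives of $\mu_w$ of order at most three are bounded. So Lemma~\ref{lem:block}(2) gives $\norm{D^i\Gamma_w}\le Cm^{3-i}$ for $i\le3$. By Lemma~\ref{lem:counter} and $R\ge m$, the product $a_w\Gamma_w$ obeys the same bounds. At each point at most one leaf contributes. The other terms of \eqref{eq:hard} have bounded second and third derivatives, because the functions $b(t_\ell)$ depend on disjoint sets of variables. Finally, $f(0)\le n$ and $\inf f\ge n-W_n-C_1m$.

(2) Let $\norm{\nabla f(t,x)}\le1/100$. If $a_w(t)>0$, then with $\zeta=U_w^*x$ we have
\begin{equation}\label{eq:xgrad}
U_w^*\nabla_xf=\zeta+a_w(t)\nabla G_{\mu_w(t)}(\zeta).
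\end{equation}
Hence Lemma~\ref{lem:block}(3) and \eqref{eq:slow} give
\begin{equation}\label{eq:small}
|\Gamma_w(t,x)|\,\norm{\nabla a_w(t)}\le1 .
\end{equation}

We walk down the tree from the root. At a node $v$ of level $\ell$, we go to $v0$ if $\sigma_v(t)<1$, and to $v1$ if $\sigma_v(t)>3r_\ell$. In both cases the chosen factor $\psi$ equals one near $t$, and the other equals zero. So whenever we reach a node $v$ of level $\ell$, the difference $\Phi-\Phi_v$ depends near $t$ only on $t_{\ell+1},\ldots,t_n$. Moreover, only leaves below $v$ can have $a_w(t)>0$.

\emph{The walk reaches a leaf.} Suppose instead that it stops at a node $v$ with $1\le\sigma_v(t)\le3r_\ell$. Let $\partial$ be the derivative with respect to $t_\ell$ in the direction $u_v$. Then $\partial b(t_\ell)\le1$, $\partial\psi_{v0}\le0$ and $\partial\psi_{v1}\ge0$. Since $\Phi_{v0}\le W_{\ell-1}$ and $\Phi_{v1}\ge0$, formula \eqref{eq:Phi} gives
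\[
\partial\Phi=\partial\Phi_v\ge h_\ell'(\sigma_v)\,\partial\sigma_v\ge5 .
\]
If $a_w(t)>0$, then $\Gamma_w$ depends on $t_\ell$ only when $e(w)=v$, and in that case $\partial\Gamma_w\le0$. With \eqref{eq:small} we obtain $\partial f\le1-5+1=-3$, a contradiction.

So the walk ends at a leaf $w$, and $a_w=1$ near $t$. By \eqref{eq:xgrad} and Lemma~\ref{lem:block}(4), $\zeta_k>1$.

\emph{This leaf is the last one.} Suppose not, and let $\ell$ be the level of $v=e(w)$. The walk went from $v$ to $v0$, so $\sigma_v(t)<1$. Since $S(\zeta_k)=1$,
\[
\nabla_{t_\ell}f=\nabla b(t_\ell)-\gamma\,\nabla\sigma_v,\qquad\gamma:=h_\ell'(\sigma_v)+10\,\nu'(\sigma_v)\ge0 .
\]
If $\sigma_v\ge-1$, then $\gamma\ge10$, and the derivative in the direction $u_v$ is at most $-4$. If $\sigma_v<-1$, then $\norm{t_\ell}>1/3$ and
\[
\inner{t_\ell}{\nabla\sigma_v}=\sigma_v+\frac1{2b(t_\ell)}<0 .
\]
The derivative in the direction $t_\ell/\norm{t_\ell}$ is then at least $\norm{t_\ell}/b(t_\ell)>1/\sqrt{10}$. Both cases contradict $\norm{\nabla f}\le1/100$.
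\end{proof}

\subsection{The lower bound}
It remains to choose the $u_v$ and $U_w$ against a given method.

\begin{proposition}\label{prop:adversary}
Let $Q=2^n(k+1)$ and $D>8\log Q$. For every deterministic method there is a function \eqref{eq:hard} with $\norm{\nabla f}>1/100$ at each of the first $Q$ queries.
\end{proposition}

\begin{proof}
On the unit sphere of $\R^D$, a cap $\{u:\inner u\theta>1/2\}$ with $\norm\theta=1$ has normalized measure at most $e^{-D/8}$ \cite[Lemma 2.2]{Ball}. Hence for any $Q$ vectors $\tau\in\R^D$ there is a unit vector $u$ with $\inner u\tau\le\norm\tau/2$ for all of them.

Divide the queries into $2^n$ consecutive rounds of length $k+1$, one for each leaf in increasing order. In the round of the leaf $w$ we make the following choices.
\begin{enumerate}
\item[(a)] On receiving query number $p\in\{0,\ldots,k\}$ of the round, we choose column $p$ of $U_w$. We take a unit vector orthogonal to the earlier columns and to the $x$-components of the $p+1$ queries of this round. These are at most $2k+1$ conditions in $\R^{2k+2}$.
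\item[(b)] At the end of the round, unless $w$ is last, we choose $u_v$ for $v=e(w)$. If $\ell$ is the level of $v$, we require $\inner{u_v}{t_\ell}\le\norm{t_\ell}/2$ for all queries made so far, in all rounds.
\end{enumerate}
We must check that the answer to each query is determined by the choices already made. Let $(t,x)$ be query number $p$ in the round of $w$.

If $u_v$ has not been chosen yet, then (b) will ensure $\sigma_v(t)<0$. Near $t$ we then have $\psi_{v0}=1$, $\psi_{v1}=0$ and $\Phi_v=\Phi_{v0}$, whatever $u_v$ turns out to be. Thus $\Phi$ and all $a_{w'}$ are determined near $t$. It remains to consider the terms $a_{w'}\Gamma_{w'}$.
\begin{itemize}
\item If $w'<w$, then $U_{w'}$ and $u_{e(w')}$ are already fixed.
\item If $w'>w$, let $v$ be the longest common prefix of $w$ and $w'$. Then $v$ is the exit of the leaf $v01\cdots1\ge w$, so $u_v$ has not been chosen. Since $w'$ begins with $v1$, we get $a_{w'}=0$ near $t$.
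\item If $w'=w$, then (a) ensures that $\zeta=U_w^*x$ has $\zeta_p=\dots=\zeta_k=0$. Its other entries are known. Since $S(0)=S'(0)=0$, the term containing $\mu_w$ contributes neither to the value nor to the gradient. By Lemma~\ref{lem:block}(1), $U_w\nabla G_0(\zeta)$ involves only the columns $0,\ldots,p$.
\end{itemize}
So all answers agree with the function obtained at the end. For the last leaf $w$, the queries of earlier rounds have $a_w(t)=0$, and those of the last round have $(U_w^*x)_k=0$. Proposition~\ref{prop:hard}(2) completes the proof.
\end{proof}

\begin{theorem}\label{thm:lower}
There are absolute constants $c,C>0$ such that, if $T\ge CJ^{2/3}$ and $J\ge C\log^2T$, then
\[
\NN(\eps)\ge c\,TJ^{1/3}.
\]
The bound already holds for smooth functions that depend on at most $J$ coordinates and satisfy $\norm{\nabla^2f}\le\alpha J^{2/3}$.
\end{theorem}

\begin{proof}
Assume \eqref{eq:normal}. Let $\rho=10\sqrt{C_*}$, and replace the function \eqref{eq:hard} by $\tilde f=100\rho\,f(\cdot/\rho)$. This multiplies gradients by $100$. By Proposition~\ref{prop:hard}(1),
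\[
\norm{D^3\tilde f}\le1,\qquad\norm{D^2\tilde f}\le\rho s^2,\qquad\tilde f(0)-\inf\tilde f\le\rho^3\,2^ns^2 .
\]
Choose $s=\lfloor(J^{2/3}/\rho)^{1/2}\rfloor$, and let $n$ be the largest integer with $\rho^32^ns^2\le T$. If $C$ is large enough, the hypotheses give $s\ge1$ and $n\ge1$.

Let $D=\lfloor8\log Q\rfloor+1$. Since $2^n\le T$ and $Q\le2T^{3/2}$, the product $nD$ is at most an absolute multiple of $\log^2T$. Also $k=s^3\le J/30$. So for large $C$, the number of variables satisfies
\[
nD+2k+2\le J\le\dim\XX .
\]
We regard $\tilde f$ as a function on $\XX$ by composing it with the orthogonal projection onto a fixed subspace of that dimension. Its Hessian has rank at most $J$ and norm at most $J^{2/3}\le\lambda_J$. Hence $\tilde f$ satisfies Assumption~\ref{ass}.

A method for $\tilde f$ induces a method for $f$. By Proposition~\ref{prop:adversary},
\[
\NN(\eps)>Q\ge2^ns^3\ge\frac{Ts}{2\rho^3}\ge c\,TJ^{1/3}.\qedhere
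\]
\end{proof}

If $T\ge J^{2/3}$, the term $J$ in Theorem~\ref{thm:upper} is at most $TJ^{1/3}$. Theorems~\ref{thm:upper} and~\ref{thm:lower} therefore prove \eqref{eq:main}. We now return to the two questions of the introduction.

\begin{corollary}\label{cor:cases}
Fix $L,\Delta,L_1,\tau,p>0$ and $\eta\ge0$, and let $\eps$ be sufficiently small. In each case below, the upper and lower bounds differ by a factor $O(\log(1/\eps))$.
\begin{enumerate}
\item Let $\XX=\R^d$ with $d\ge C\log^2(1/\eps)$, and let the gradient be $L_1$-Lipschitz. Then, uniformly in $d$,
\[
\NN(\eps)=\tilde\Theta\Big(\min\big\{d^{1/3}L^{1/2}\Delta\,\eps^{-3/2},\ L_1^{1/2}L^{1/4}\Delta\,\eps^{-7/4}\big\}\Big).
\]
\item Let $\dim\XX=\infty$ and $\lambda_j=\tau j^{-\eta}$. Then $\NN(\eps)=\tilde\Theta\big(T(\tau/\alpha)^{1/(3\eta+2)}\big)$.
\item Let $\dim\XX=\infty$, and replace Assumption~\ref{ass}(3) by the Schatten bound $\sum_js_j(\nabla^2f(x))^p\le\tau^p$. Then the complexity is $\tilde\Theta\big(T(\tau/\alpha)^{p/(2p+3)}\big)$. For the nuclear norm, $p=1$, it is
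\[
\tilde\Theta\big(\tau^{1/5}L^{2/5}\Delta\,\eps^{-8/5}\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We always have $J^{2/3}\le\kappa=O(\eps^{-1/2})$, so $T\ge CJ^{2/3}$ for small $\eps$. In (1) and (2), the value of $J$ is given in Example~\ref{ex}, and it is at least $C\log^2T$ for small $\eps$. So \eqref{eq:main} applies.

In (3), take $\lambda_j=\tau j^{-1/p}$. The Schatten bound implies $s_j(\nabla^2f)\le\lambda_j$, so the upper bound of (2) applies with $\eta=1/p$. Conversely, the hard functions of Theorem~\ref{thm:lower} satisfy $\sum_js_j(\nabla^2f)^p\le J\lambda_J^p=\tau^p$.
\end{proof}

\subsection{General remarks}

\subsubsection*{Relation to adaptive ensemble Kalman inversion}
From \cite{PS22} we take the plan of the method: a Tikhonov problem, a Nystr\"om approximation of the operator in it, a rank governed by the regularization parameter, and a discrepancy test. There, the low-rank operator replaces the exact one, so its error must be small compared with a power of $\alpha$. Here it serves as a preconditioner, and its error may be as large as $\alpha J^{2/3}$. This slack lets one approximation serve for $J^{2/3}$ Newton steps.

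\subsubsection*{Relation to other Newton-type methods}
Several ingredients of the upper bound are known. Nystr\"om preconditioning of regularized systems is analyzed in \cite{FTU}. Conjugate gradients that either solve a regularized Newton system or detect negative curvature appear in \cite{ROW}. The polynomial that removes outlying eigenvalues goes back to \cite{AL}, and spectral information is recycled between regularized Newton steps in \cite{Hohage}. The reuse of a Hessian over many steps is taken from \cite{DCJ}, and its balance against an accelerated inner solver from \cite{ABSZ}. The upper bound in Corollary~\ref{cor:cases}(1) is thus known up to logarithms. What Theorem~\ref{thm:upper} adds is the replacement of the dimension by the critical rank, without randomization.

\subsubsection*{Relation to earlier lower bounds}
Rotations chosen against the method are the resisting oracle of \cite{NY}. The nonconvex links of our block follow \cite{CDHS2}. Slow quadratic chains between nonconvex links are used in \cite{LTZJ} for min-max problems, and a block-chain construction gives the bound $\eps^{-7/4}$ in \cite{Zhou}. We do not claim the case of unrestricted dimension as new. Hidden descent paths in low dimension appear in \cite{Vav,BM}. The new element is the counter \eqref{eq:Phi}, which runs $2^n$ blocks in the same variables and loses only a constant factor.

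\section{Conclusions}

For deterministic methods, the price of having gradients instead of Hessians is the cube root of the critical rank, up to one logarithm. In particular, the factor $d^{1/3}$ of \cite{ABSZ} cannot be lowered, and the optimal exponent for Hessians of bounded nuclear norm is $8/5$.

Three points remain open. The lower bound does not cover randomized methods. It does not cover the ranges $J\ll\log^2T$ and $T\ll J^{2/3}$, although in the first of these Theorem~\ref{thm:upper} already gives the rate $\tilde O(T)$ of cubic regularization. We also do not know whether the logarithm in \eqref{eq:main} is needed. All our bounds count gradient evaluations, and we make no claim about arithmetic cost or floating-point behavior.

\appendix
\section{Appendix: Hessian products from gradients}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:surrogate}]
Orthonormalize the requests as they arrive, obtaining $w_1,w_2,\ldots$ By linearity it suffices to answer for these vectors. Let $\Pi_i$ be the orthogonal projection onto $\operatorname{span}\{w_1,\ldots,w_i\}$, with $\Pi_0=0$. With $\delta_i=1/(10i)$, one gradient evaluation gives
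\[
d_i:=\frac{\nabla f(x+\delta_iw_i)-\nabla f(x)}{\delta_i}=\nabla^2f(x)w_i+e_i,\qquad\norm{e_i}\le\delta_i/2 .
\]
We return the vector
\[
\tilde d_i:=(1-\Pi_{i-1})d_i+\sum_{j<i}\langle\tilde d_j,w_i\rangle w_j .
\]
Put $e_i'=(1-\Pi_{i-1})e_i$, and define the self-adjoint operators
\[
E_iz:=\inner{w_i}ze_i'+\inner{e_i'}zw_i-\inner{e_i'}{w_i}\inner{w_i}zw_i,\qquad H:=\nabla^2f(x)+\sum_{i\le N}E_i .
\]
We have $E_jw_i=0$ for $j>i$, $E_iw_i=e_i'$, and $E_jw_i\in\R w_j$ for $j<i$. Hence $(1-\Pi_{i-1})Hw_i=(1-\Pi_{i-1})d_i$. The symmetry of $H$ and induction on $i$ then give $Hw_i=\tilde d_i$ for all $i\le N$.

In an orthonormal basis extending $(w_i)$, the operator $E_i$ occupies only the part of row and column $i$ with indices at least $i$. The $E_i$ are thus orthogonal in the Hilbert--Schmidt inner product, and
\[
\norm{H-\nabla^2f(x)}^2\le\sum_i2\norm{e_i'}^2\le\frac12\sum_i\delta_i^2\le\frac{\pi^2}{1200}<\frac1{100}.\qedhere
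\]
\end{proof}

\end{document}
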